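# Long-Time Relaxation in the Semiclassical Limit of the Focusing Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We determine the long-time behavior of the mass density in the semiclassical limit of the focusing nonlinear Schrödinger equation. For every real-valued, real analytic Schwartz datum $A$, we prove that $|\psi|^2$ converges weakly to $A^2$ when $\varepsilon\to0$, $t\to\infty$ and $\varepsilon t\to0$. Thus, after breaking, the pulse returns to its initial density profile. In the same limit, the Zakharov-Shabat spectrum of every spatial window converges to the density of states of a bound state soliton condensate. For bell-shaped data this holds at most times of any long interval, however late, and it extends to non-degenerate smooth data on intervals of length $1/\varepsilon$. The results concern the true solution and use neither randomness nor a finite gap ansatz. The proof combines a maximum principle for Green's potentials with a gap principle for interpolation on a lattice.

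## 1. INTRODUCTION

Let $A\not\equiv0$ be a real-valued Schwartz function, let $A_*=\max|A|$, and let $\psi$ solve
$$
i\varepsilon\psi_t+\frac{\varepsilon^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=A(x). \tag{1}
$$
We write the Zakharov-Shabat system as
$$
\varepsilon\Psi_x=\begin{pmatrix}z&\psi\\-\bar\psi&-z\end{pmatrix}\Psi,\qquad z\in\Pi=\{\operatorname{Re}z>0\}. \tag{2}
$$
The customary spectral parameter is $iz$, so the "spike" of Kamvissis and Rakhmanov [1] is the real segment $(0,A_*]$. Define the Weyl density
$$
u(\kappa,x)=\frac{\kappa}{\pi\sqrt{A(x)^2-\kappa^2}}\quad\text{for }0<\kappa<|A(x)|, \tag{3}
$$
with $u=0$ otherwise, and set $\rho(\kappa)=\int u(\kappa,x)\,dx$.

We call $A$ *analytic* if it is real analytic on $\mathbb R$; no strip of analyticity is required. We call it *bell-shaped* if it is positive, even and nonincreasing on $[0,\infty)$.

A level $\kappa\in(0,A_*)$ is *regular* if it is not a critical value of $|A|$. Regular levels form an open set of full measure. At such a level, $\{|A|>\kappa\}$ consists of finitely many intervals, the *wells*. A well $W$ moves smoothly with $\kappa$ and carries the smooth functions
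$$
\Phi_W=\int_W\sqrt{A^2-\kappa^2}\,dx,\qquad \rho_W=-\frac{\Phi_W'}{\pi}=\int_Wu\,dx,\qquad T_W=\frac{\pi\rho_W}{2\kappa}=\frac12\int_W\frac{dx}{\sqrt{A^2-\kappa^2}}. \tag{4}
$$
We call $A$ *non-degenerate* if, for almost every $\kappa$, all wells have $T_W'(\kappa)\ne0$. Analytic data are always non-degenerate (Lemma 1).

DEFINITION. Times $t=t(\varepsilon)$ are *relaxed* if the following hold as $\varepsilon\to0$, possibly along a sequence.

(R1) The mass is distributed as it was initially:
$$
\Delta(\varepsilon,t):=\sup_x\Big|\int_{-\infty}^x\big(|\psi(y,t)|^2-A(y)^2\big)\,dy\Big|\to0 .
$$

(R2) For every interval $I$, the eigenvalues $z_j\in\Pi$ of (2) with the truncated potential $\psi(\cdot,t)1_I$, counted with multiplicity, satisfy
$$
\varepsilon\sum_j\delta_{z_j}\to\Big(\int_Iu(\kappa,x)\,dx\Big)d\kappa\qquad\text{vaguely in }\Pi .
$$

Our goal is to show that late times are relaxed. We prove the following.

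* For every analytic $A$, with any number of humps and sign changes, all times with $t\to\infty$ and $\varepsilon t\to0$ are relaxed (Theorem 4). In particular
$$
\lim_{t\to\infty}\ \limsup_{\varepsilon\to0}\ \Delta(\varepsilon,t)=0. \tag{5}
$$
* For analytic bell-shaped $A$, all but a vanishing fraction of the times in any interval of length tending to infinity are relaxed, wherever the interval lies. For non-degenerate bell-shaped $A$ without analyticity, the same holds on intervals of length at least $c/\varepsilon$ (Theorem 5).
* For all these data, times with $\varepsilon t\to\tau$ are relaxed unless $\tau$ lies in a countable set. For $A=\operatorname{sech}x$, relaxation can fail only within a bounded distance of the rational multiples of the soliton period (Theorem 6).

For self-adjoint problems, the theory of Lax and Levermore [3] describes the semiclassical limit at all times. In the focusing case the modulation equations are elliptic and the solution passes through a succession of caustics. Kamvissis, McLaughlin and Miller [2] developed the steepest descent analysis for soliton ensembles, in which the scattering data are replaced by their WKB approximation. Kamvissis and Rakhmanov [1] studied the max-min Green's energy problem whose solution, an S-curve in the sense of [4], supplies the contour at a fixed point $(x,t)$. Lyng and Miller [5] found that the second caustic depends on the discreteness of the spectrum, and that the analysis has to be rebuilt whenever a band crosses the spike. The first breaking is analyzed in [6, 7], and the true scattering data in [8, 9, 10]. Biondini and Oregero [11] list the behavior beyond the second caustic as open.

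The closest earlier theorem known to us is the long-time limit of Tovbis, Venakides and Zhou [12]. It treats an explicit family of data with a fast phase and no solitons. Real data lie at the opposite extreme, since their solitons carry almost all the mass and do not separate on these time scales.

Here the physical literature suggests that a soliton gas forms [13]. For a constant background, (3) is the density of states of the bound state condensate of El and Tovbis [14]. Gelash et al. [15] used it, with random phases, to model the late stage of modulational instability. Rigorous constructions such as [16, 17] start from prescribed or random spectral data. We show that this density of states is reached by the deterministic evolution of one fixed pulse.

We do not follow the S-curve through the caustics. The argument has four steps.

(i) The Jost solutions are compared with two Green's potentials that do not depend on $t$. If the comparison fails, it fails at a point of the spike.

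(ii) Magnifying that point gives two holomorphic functions of too small a growth whose ratio interpolates the norming constants. We call this a resonance.

(iii) Resonances for two nearby sequences determine each other, and this excludes long chains of them.

(iv) At late times, translating the lattice of eigenvalues, or advancing $t$ by multiples of $T_W$, produces such chains.

Step (iii) adapts the cross-determinant argument familiar from Diophantine and Padé approximation. The freedom to change the interpolant of the norming constants, used in (iv), was exploited in [2, 5].

Sections 2 and 3 collect the scattering theory and section 4 proves the gap principle. Sections 5 and 6 carry out the comparison, and section 7 contains the main theorems. The WKB analysis is in Appendix A1. Appendix A2 extends the comparison to data that are not bell-shaped.

REMARKS.

1. The condition $t\to\infty$ is needed. For $A=\operatorname{sech}x$ and $\varepsilon=1/N$, the limiting density at $x=0$ doubles between $t=0$ and $t=1/2$ (see [2, 7]). Since $|\psi|$ then has period $\pi/(2\varepsilon)$, exceptional late times also occur.

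2. Non-degeneracy excludes profiles such as the semicircle, for which $T_W$ is constant. Its soliton ensembles, studied in [7], have equally spaced squared eigenvalues and so recur with a period independent of $\varepsilon$.

## 2. JOST SOLUTIONS AND GREEN'S POTENTIALS

Let $\Psi^\mp=e^{\pm zx/\varepsilon}m^\mp$ be the Jost solutions of (2), with $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. We use the following standard facts [18].

The vectors $m^\pm$ are holomorphic in $\Pi$ and continuous up to the boundary. From (2),
$$
\varepsilon\partial_x|m^-|^2=-4\operatorname{Re}z\,|m_2^-|^2,\qquad \varepsilon\partial_x|m^+|^2=4\operatorname{Re}z\,|m_1^+|^2 . \tag{6}
$$
So $|m^\pm|$ are monotone in $x$ and at most $1$. If $\mathcal T(x,t,z)$ is the propagator of the time equation of the Lax pair, which is entire in $z$, then
$$
m^\pm(x,t,z)=e^{\pm iz^2t/\varepsilon}\,\mathcal T(x,t,z)\,m^\pm(x,0,z). \tag{7}
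$$

Let $a_I$ be the function $\det(m^-,m^+)$ for the potential $\psi1_I$. Its zeros are the eigenvalues in (R2). We have $|a_I|\le1$, $a_{(-\infty,x)}=m_1^-(x)$ and $a_{(x,\infty)}=m_2^+(x)$. For fixed $\varepsilon,t$, as $z\to\infty$ in $\bar\Pi$,
$$
a_I(z)=1-\frac1{2\varepsilon z}\int_I|\psi|^2dx+O(z^{-2}),\qquad m_2^-,\ m_1^+=O(z^{-1}). \tag{8}
$$

For a density $n$ on $(0,A_*)$, define the Green's potential
$$
G[n](z)=\frac1\pi\int\log\Big|\frac{z+\kappa}{z-\kappa}\Big|\,n(\kappa)\,d\kappa .
$$
With the square root asymptotic to $z$ at infinity, put
$$
v_I(z)=\operatorname{Re}\int_I\big(\sqrt{z^2-A^2}-z\big)\,dx=-G\Big[\pi\int_Iu\,dx\Big](z). \tag{9}
$$
For each $x$ the two sides have the same Laplacian and zero boundary values, which proves the identity. Since $|\sqrt{z^2-A^2}-z|\le|A|$, the function $v_I$ is continuous on $\bar\Pi$ and vanishes on $\partial\Pi$ and at infinity.

For fixed $x$ we write
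$$
v^-=v_{(-\infty,x)}=-G[\alpha],\qquad v^+=v_{(x,\infty)}=-G[\beta],\qquad\alpha+\beta=\pi\rho .
$$
Call $\kappa$ *admissible* if it is regular and differs from $|A(x)|$. Near such a point $\alpha,\beta$ are smooth, so the Plemelj formulas give
$$
\begin{aligned}
v^-(z)&=\operatorname{Re}l^-(z)+\alpha(\kappa)|\operatorname{Im}z|+o(|z-\kappa|),\\
v^+(z)&=\operatorname{Re}l^+(z)+\beta(\kappa)|\operatorname{Im}z|+o(|z-\kappa|),\\
G[\rho](z)&=\operatorname{Re}l^0(z)-\rho(\kappa)|\operatorname{Im}z|+o(|z-\kappa|).
\end{aligned} \tag{10}
$$
Here $l^\pm,l^0$ are the real affine functions tangent at $\kappa$ to the left-hand sides along the real axis. The errors are locally uniform in $\kappa$.

LEMMA 1. Every analytic $A$ is non-degenerate.

PROOF: The critical values of $|A|$ can accumulate only at $0$, and $T_W$ is analytic while the endpoints of $W$ are simple turning points. Follow $W$ as $\kappa$ decreases. The continuation stops at some $\kappa_1\ge0$, where an endpoint either reaches a multiple zero of $A^2-\kappa_1^2$ or escapes to infinity. In both cases $(A^2-\kappa_1^2)^{-1/2}$ is not integrable over the limiting interval, so $T_W\to\infty$ by Fatou's lemma. Hence $T_W$ is not constant and the zeros of $T_W'$ are isolated. ∎

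## 3. THE LATTICE OF NODES

From now on $A$ is analytic or bell-shaped. A *scale* is a function $L(\varepsilon)\to\infty$ with $\varepsilon L\to0$. If $A$ is not analytic, we also require $L\le\sqrt{\log(1/\varepsilon)}$.

PROPOSITION 1. Let $W$ be a well at an admissible level $\kappa_0$. In a fixed neighborhood of $\kappa_0$ there are, for small $\varepsilon$, real points called *nodes*, with spacing of order $\varepsilon$, having the following properties.

For every scale $L$ and node $\kappa$ near $\kappa_0$ there is a holomorphic map $z_\kappa(\zeta)$ on $|\zeta|<4L$, real on the real axis, with $z_\kappa(0)=\kappa$. It sends the integers to consecutive nodes, and uniformly in $\kappa$ and $\zeta$,
$$
z_\kappa'=\varepsilon\Big(\frac1{\rho_W(\kappa)}+o(1)\Big),\qquad z_\kappa''=\varepsilon^2\Big(-\frac{\rho_W'(\kappa)}{\rho_W(\kappa)^3}+o(1)\Big). \tag{11}
$$

If $A$ is bell-shaped, the nodes are eigenvalues, and at $t=0$ we have $\Psi^-=\pm\Psi^+$ there, with alternating signs.

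PROOF: See Appendix A1. ∎

Set
$$
\omega_\kappa(\zeta)=\frac{2z_\kappa(\zeta)^2}{\varepsilon},\qquad f_j(\kappa,t)=(-1)^je^{-it\omega_\kappa(j)} .
$$
By (4) and (11),
$$
\omega_\kappa'=\frac{2\pi}{T_W(\kappa)}+o(1),\qquad \omega_\kappa''=\varepsilon\big(\theta(\kappa)+o(1)\big),\qquad\text{where }\ \theta=\frac1{\rho_W}\Big(\frac{2\pi}{T_W}\Big)' . \tag{12}
$$
Non-degeneracy says that $\theta\neq0$ almost everywhere. For bell-shaped data, (7) gives, with a sign independent of $j$,
$$
m^-(x,t,z)=\pm f_j(\kappa,t)\,e^{-2xz/\varepsilon}\,m^+(x,t,z)\qquad\text{at }z=z_\kappa(j). \tag{13}
$$

## 4. A GAP PRINCIPLE

This section uses only function theory. Fix $\eta\in(0,1)$.

DEFINITION. Let $\sigma\in[0,\pi]$ and $0<D<L$. A unimodular sequence $(f_j)_{|j|<L}$ is *$(\sigma,L,D)$-resonant* if there are holomorphic functions $P,Q$ on $|\zeta|<L$ such that
$$
\begin{gathered}
|P(\zeta)|\le e^{(\sigma-\eta)|\operatorname{Im}\zeta|+D},\qquad |Q(\zeta)|\le e^{(\pi-\sigma-\eta)|\operatorname{Im}\zeta|+D},\\
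|P(j)-f_jQ(j)|\le e^{-L}\quad(|j|<L),\qquad \max_{|\zeta|\le D}\big(|P|+|Q|\big)\ge1 .
\end{gathered} \tag{14}
$$

As long as $D<L$, resonance survives decreasing $L$, increasing $D$, and multiplying $f$ by a unimodular constant. The translate $(f_{j+m})$ is $(\sigma,L-|m|,D+|m|)$-resonant.

The two growth rates in (14) add up to less than $\pi$, the type of $\sin\pi\zeta$. We exploit this through a local form of Carlson's theorem.

LEMMA 2. Let $R\in\mathbb N+\frac12$, let $F$ be holomorphic near $|\zeta|\le R$, and let $|\zeta_0|\le R/2$.

(i) If $|F|\le Me^{(\pi-\eta)|\operatorname{Im}\zeta|}$ and $|F(j)|\le\mu$ at the integers, then
$$
|F(\zeta_0)|\le Ce^{4|\zeta_0|}\big(Me^{-\eta R/2}+R\mu\big)
$$
with an absolute constant $C$.

(ii) If $|F|\le Me^{-\eta|\operatorname{Im}\zeta|}$, then $|F(\zeta_0)|\le e^{|\zeta_0|}Me^{-\eta R/2}$.

PROOF: Let $g(\zeta)=e^{-\eta\zeta^2/(2R)}$, so that $|g(\zeta_0)|^{-1}\le e^{|\zeta_0|/2}$. On $|\zeta|=R$ we have $|\operatorname{Im}\zeta|\ge(\operatorname{Im}\zeta)^2/R$, hence $|g|e^{-\eta|\operatorname{Im}\zeta|}\le e^{-\eta R/2}$. The maximum principle for $Fg$ gives (ii).

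On the same circle $|\sin\pi\zeta|\ge ce^{\pi|\operatorname{Im}\zeta|}$. Part (i) now follows from the residue formula
$$
\frac{F(\zeta_0)g(\zeta_0)}{\sin\pi\zeta_0}=\frac1{2\pi i}\oint_{|\zeta|=R}\frac{Fg\,d\zeta}{(\zeta-\zeta_0)\sin\pi\zeta}+\sum_{|j|<R}\frac{(-1)^jF(j)g(j)}{\pi(\zeta_0-j)} .\qquad∎
$$

THEOREM 1. (The gap principle) There are $K\in\mathbb N$, $\delta\in(0,1)$ and $L_0$, depending only on $\eta$, with the following property. Let $L\ge L_0$, $\sigma\in[0,\pi]$, $d\in\{1,2\}$, and let $\gamma$ be real with $\eta/8\le|\gamma|\le\eta/2$. Suppose that unimodular sequences $f^0,\dots,f^K$ satisfy $f_j^{k+1}=e^{ih_k(j)}f_j^k$, where $h_k$ is holomorphic on $|\zeta|<L$ and
$$
\big|h_k(\zeta)-c_k-\gamma L(\zeta/L)^d\big|\le\delta L,\qquad c_k\in\mathbb R. \tag{15}
$$
Then at least one $f^k$ is not $(\sigma,L,\delta L)$-resonant.

PROOF: Fix $K$. Suppose that there are counterexamples with $\delta\to0$ and $L\to\infty$, and let $P_k,Q_k$ be the functions in (14). We may assume that $d$ is fixed and $\gamma$ converges. We shall bound $K$ in terms of $\eta$.

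*Passing to the limit.* Neither $P_k$ nor $Q_k$ can be $O(e^{-cL})$ on a disc $|\zeta|\le rL$ along a subsequence, for fixed $c,r>0$. Indeed, the other function would then be exponentially small at the integers of this disc. By Lemma 2(i) both would tend to zero on $|\zeta|\le\delta L$, contrary to (14).

By compactness of subharmonic functions ([19], section 3.2), along a subsequence
$$
L^{-1}\log|P_k(Lw)|\to p_k(w),\qquad L^{-1}\log|Q_k(Lw)|\to q_k(w)
$$
in $L^1_{\rm loc}(|w|<1)$ and almost everywhere. The limits are subharmonic and at most $\pi|w|$. By Hartogs' lemma and the preceding paragraph, their suprema over every disc about $0$ are nonnegative. Upper semicontinuity gives $p_k(0)=q_k(0)=0$.

For $r\le1/2$, the function $p_k(rw)/r$ is subharmonic in $|w|<2$, is at most $2\pi$, and vanishes at $0$. The Riesz representation bounds such functions in $L^2(|w|<1)$. The same applies to $q_k$. Thus, with an absolute constant $C$,
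$$
\frac1{\pi r^2}\int_{|w|<r}(p_k^2+q_k^2)\le Cr^2 . \tag{16}
$$

*Comparing neighbors.* Let
$$
F_k=P_{k+1}Q_k-e^{ih_k}P_kQ_{k+1}.
$$
By (14), $|F_k(j)|\le2e^{-L+\delta L}$. By (15), $|\operatorname{Im}h_k|\le\eta|\operatorname{Im}\zeta|+\delta L$, so
$$
|F_k|\le2e^{(\pi-\eta)|\operatorname{Im}\zeta|+3\delta L}.
$$
Lemma 2(i) yields $|F_k|\le e^{-\eta L/4+o(L)}$ for $|\zeta|\le\eta L/16$.

Let $Z$ be the set of $|w|<\eta/16$ at which all $|p_k|,|q_k|$ are less than $\eta/8$. At almost every point of $Z$, the first term of $F_k$ is exponentially larger than $F_k$. The two terms therefore have the same exponential rate:
$$
p_{k+1}+q_k=p_k+q_{k+1}-\gamma\operatorname{Im}(w^d) .
$$
Summing over $k$, we get
$$
(p_K-q_K)-(p_0-q_0)=-K\gamma\operatorname{Im}(w^d)\qquad\text{a.e. on }Z. \tag{17}
$$

*The contradiction.* Take $r=K^{-2/3}$, with $K$ so large that $r<\eta/16$. By (16) and Chebyshev's inequality, the proportion of the disc $|w|<r$ outside $Z$ is at most $CKr^2/\eta^2$. This is less than $1/4$ for large $K$. On half of this disc $|\operatorname{Im}(w^d)|\ge cr^2$.

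So the modulus of the left side of (17) has mean at least $c'K\eta r^2$ over the disc. By (16) that mean is at most $C'r$. Hence $\eta K^{1/3}$ is bounded by an absolute constant, which is false for $K$ large. ∎

## 5. COMPARISON WITH A GREEN'S POTENTIAL

Fix $x$, $\eta$ and a scale $L$. Let $J$ be a finite union of disjoint compact intervals of admissible levels, each so short that Proposition 1 and Appendix A1 apply in a neighborhood of it.

Call an interval of $J$ *inner* if it lies below $|A(x)|$. In that case $W$ denotes the well containing $x$, and we put
$$
\sigma(\kappa)=\frac{\pi}{\rho_W(\kappa)}\int_{W\cap(-\infty,x)}u(\kappa,y)\,dy\in[0,\pi].
$$
On the other intervals $W$ is any well. Choose $C_0$ so that every point of $J$ is at distance less than $C_0\varepsilon$ from a node.

THEOREM 2. There is $D=D(\varepsilon)=o(L)$ with the following property. Call a node $\kappa$ within $C_0\varepsilon$ of an inner interval *bad at time $t$* if $f(\kappa,t)$ is $(\sigma(\kappa),L,D)$-resonant. Let $B$ be the union of $(0,A_*)\setminus J$ and the open intervals of radius $C_0\varepsilon$ about the bad nodes. Then, for small $\varepsilon$,
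$$
\varepsilon\log|m^\pm(x,t,z)|\le v^\pm(z)+G[n](z)\quad(z\in\Pi),\qquad n=\rho\,(\eta+\pi1_B). \tag{18}
$$
For bell-shaped $A$ this holds for all real $t$. For analytic $A$ it holds for $|t|\le t_{\max}(\varepsilon)$, whenever $\varepsilon\log(2+t_{\max})\to0$.

PROOF: Let
$$
U=\max_\pm\big(\varepsilon\log|m^\pm|-v^\pm-G[n]\big).
$$
This function is upper semicontinuous, with upper limit at most $0$ on $\partial\Pi$ and at infinity. Since $n\ge\alpha,\beta$ on $B$, it is subharmonic outside the compact set $J\setminus B$. If $M=\sup U>0$, the supremum is therefore attained at some $\kappa_*\in J\setminus B$.

Let $\kappa$ be the nearest node. Write $z=z_\kappa(\zeta)$, $\rho_0=\rho_W(\kappa)\le\rho(\kappa)$ and $\kappa_*=z_\kappa(\zeta_*)$, where $\zeta_*\in[-1,1]$. The function
$$
s(\zeta)=-\varepsilon^{-1}\big(M+\pi G[\rho1_B](z)+\eta\operatorname{Re}l^0(z)\big)
$$
is finite and subharmonic. From $U\le M$, (10) and (11),
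$$
\log|m^-|-\frac{\operatorname{Re}l^-}{\varepsilon}+s\le\Big(\frac{\alpha(\kappa)}{\rho_0}-\eta\Big)|\operatorname{Im}\zeta|+o(L), \tag{19}
$$
and likewise with $m^+,l^+,\beta$. The error does not depend on $t$, $B$ or $M$. For one of the two signs, the left side at $\zeta_*$ is $o(1)$. Choose a unit row vector $\mathbf e$ with $|\mathbf e\,m^\pm|=|m^\pm|$ at $\kappa_*$ for that sign.

The Ohsawa-Takegoshi theorem [20], in one variable, provides a holomorphic function $H$ on $|\zeta|<4L$ with
$$
H(\zeta_*)=2e^{s(\zeta_*)},\qquad\int_{|\zeta|<4L}|H|^2e^{-2s}\le CL^2,
$$
where $C$ is absolute. Set
$$
P=He^{-l^-/\varepsilon}\,\mathbf e\,m^-,\qquad Q=He^{-l^+/\varepsilon}\,\mathbf e\,m^+ .
$$
By (19) and the mean value inequality on unit discs, for $|\zeta|<3L$,
$$
|P|\le e^{(\alpha/\rho_0-\eta)|\operatorname{Im}\zeta|+o(L)},\qquad|Q|\le e^{(\beta/\rho_0-\eta)|\operatorname{Im}\zeta|+o(L)},\qquad|P(\zeta_*)|+|Q(\zeta_*)|\ge1 . \tag{20}
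$$

Now let $A$ be bell-shaped, so that $\alpha+\beta=\pi\rho_0$. By (13),
$$
P(j)=\pm f_j(\kappa,t)\,e^{(l^+-l^--2xz)/\varepsilon}\,Q(j). \tag{21}
$$
For real $z>0$, formula (9) gives
$$
v^--v^++2xz=2\int_0^x\sqrt{(z^2-A^2)_+}\,dy .
$$

If $\kappa_*<A(x)$, this vanishes near $\kappa$, so the exponential in (21) equals $1$. Also $\alpha/\rho_0=\sigma(\kappa)$. Take $D\ge1$ to dominate the errors in (20). Then $\kappa$ is bad, contrary to $\kappa_*\notin B$.

If $\kappa_*>A(x)$ and $x>0$, then $\beta=0$ and $P(j)=O(e^{-c/\varepsilon})$. Lemma 2(i) for $P$ and Lemma 2(ii) for $Q$ contradict the last inequality in (20). For $x<0$ we exchange $P$ and $Q$. Hence $M\le0$.

For general analytic data, the passage from (20) to a contradiction is given in Appendix A2. ∎

## 6. FROM THE COMPARISON TO RELAXATION

Inequality (18) is one-sided. Conservation of mass supplies the other side.

THEOREM 3. Let $t=t(\varepsilon)$. Suppose that for each rational $x$ there are densities $n_\varepsilon\ge0$ on $(0,A_*)$ with $\int\kappa\,n_\varepsilon\,d\kappa\to0$ and
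$$
\varepsilon\log|m^\pm(x,t,\cdot)|\le v^\pm+G[n_\varepsilon]\quad\text{in }\Pi .
$$
Then these times are relaxed.

PROOF: Multiply the inequality for $m^-$ by $z$ and let $z\to+\infty$. By (8) and (9),
$$
\int_{-\infty}^x|\psi|^2dy\ge\int_{-\infty}^xA^2dy-\frac4\pi\int\kappa\,n_\varepsilon\,d\kappa .
$$
The inequality for $m^+$ gives the same bound on $(x,\infty)$. Since $\int|\psi|^2=\int A^2$, both masses converge. Monotonicity in $x$ makes the convergence uniform, which is (R1).

Next, $G[n_\varepsilon]\to0$ in $L^1_{\rm loc}(\Pi)$, so
$$
(\varepsilon\log|m^\pm|-v^\pm)_+\to0\quad\text{in }L^1_{\rm loc}(\Pi). \tag{22}
$$
By (6) this extends to all real $x$.

We claim that if $(\varepsilon\log|a_I|-v_I)_+\to0$ in $L^1_{\rm loc}$, then $\varepsilon\log|a_I|\to v_I$ in $L^1_{\rm loc}$. Apply Carleman's formula [21] to $a_I(1/z)$ in a half-disc. The terms from the zeros and from the imaginary axis have a fixed sign, because $|a_I|\le1$. With (8) we obtain, for every $R>0$,
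$$
-R\int_{-\pi/2}^{\pi/2}\varepsilon\log|a_I(Re^{i\varphi})|\cos\varphi\,d\varphi\le\frac\pi4\int_I|\psi|^2dx .
$$
So no subsequence tends to $-\infty$. By Fatou's lemma and (R1), any limit $w\le v_I$ satisfies this inequality for almost every $R$, with $A^2$ in place of $|\psi|^2$.

The expansion of (9) in odd powers of $1/z$ shows that $v_I$ gives equality when $R>A_*$. Hence $w=v_I$ for $|z|>A_*$. The maximum principle for $w-v_I$ extends this to $\Pi\setminus(0,A_*]$, and the claim follows.

By (22) the claim applies to half-lines and to $I=\mathbb R$. For $I=(x_1,x_2)$, expressing the transfer matrix through the Jost solutions gives
$$
a_{\mathbb R}\,a_I=m_1^-(x_2)m_2^+(x_1)-e^{-2z|I|/\varepsilon}m_1^+(x_2)m_2^-(x_1).
$$
Up to an error tending to zero in $L^1_{\rm loc}$, it follows that
$$
\varepsilon\log|a_I|\le\max\big(v_I,\,-2|I|\operatorname{Re}z-v_I\big)=v_I ,
$$
since $v_I\ge-|I|\operatorname{Re}z$. So the claim applies to every interval. Taking Laplacians and using (9) gives (R2). ∎

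## 7. THE RELAXATION THEOREMS

Let $A$ be non-degenerate. Given $x$ and $\eta$, we can choose $J$ so that $\theta\ne0$ on its inner intervals and $\int_{(0,A_*)\setminus J}\kappa\rho\,d\kappa\le\eta$. If $N(t)$ is the number of bad nodes, the density in (18) satisfies
$$
\int\kappa\,n\,d\kappa\le C\eta+C_J\,\varepsilon N(t), \tag{23}
$$
where $C$ depends only on $A$. By Theorems 2 and 3 and a diagonal argument in $\eta$, it is enough to show that $\varepsilon N(t)\to0$ for each $x$ and $\eta$. The scale $L$ is at our disposal.

THEOREM 4. Let $A$ be analytic. If $t\to\infty$ and $\varepsilon t\to0$, then the times $t$ are relaxed. In particular (5) holds.

PROOF: Take $L=1/(\varepsilon\sqrt t)$, and suppose that a node $\kappa$ is bad. Let $m$ be the integer part of $\eta/(3\varepsilon t|\theta(\kappa)|)$. Then $m\to\infty$ and $m=o(L)$. For small $\varepsilon$, all the translates $f^k_j=f_{j+km}(\kappa,t)$, $0\le k\le K$, are thus $(\sigma(\kappa),L/2,\delta L/2)$-resonant.

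Consecutive translates are related by
$$
h_k(\zeta)=\pi m-t\big(\omega_\kappa(\zeta+km+m)-\omega_\kappa(\zeta+km)\big). \tag{24}
$$
By (12),
$$
h_k'=-\varepsilon tm\,(\theta(\kappa)+o(1))=\pm\eta/3+o(1).
$$
This contradicts Theorem 1 with $d=1$. So $N(t)=0$ for small $\varepsilon$.

If (5) failed, we could choose $t_k\to\infty$ and $\varepsilon_k<t_k^{-2}$ with $\Delta(\varepsilon_k,t_k)$ bounded below, contrary to what we have just proved. ∎

At much later times we no longer know the phases $f_j(\kappa,t)$. But Theorem 1 places no condition on $f^0$, so it suffices to know how they change.

THEOREM 5. Let $I_\varepsilon$ be time intervals of length $\Lambda=\Lambda(\varepsilon)$. Assume one of the following.

(a) $A$ is analytic and bell-shaped, and $\Lambda\to\infty$.

(b) $A$ is bell-shaped and non-degenerate, and $\Lambda\ge c/\varepsilon$ for some $c>0$.

(c) $A$ is analytic, $\Lambda\to\infty$, and $\varepsilon\log\sup_{I_\varepsilon}|t|\to0$.

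Then there are sets $E_\varepsilon\subset I_\varepsilon$ of measure $o(\Lambda)$ such that every choice of times $t(\varepsilon)\in I_\varepsilon\setminus E_\varepsilon$ is relaxed. In particular
$$
\frac1\Lambda\int_{I_\varepsilon}\Delta(\varepsilon,t)\,dt\to0 .
$$

PROOF: Take $L=\max(\varepsilon^{-1/2},\varepsilon^{-1}\Lambda^{-1/2})$ in cases (a) and (c), and $L=\sqrt{\log(1/\varepsilon)}$ in case (b). In each case $\varepsilon L\Lambda\to\infty$.

Fix $\nu>0$. By Szemerédi's theorem [22] there is $k_0$ such that every subset of $\{1,\dots,k_0\}$ with at least $\nu k_0$ elements contains an arithmetic progression of $K+1$ terms.

For a node $\kappa$ near an inner interval, let $t_1$ be the least multiple of $2\pi/\omega_\kappa'(0)$ exceeding $\eta/(\varepsilon|\theta(\kappa)|L)$. Since $\varepsilon L\to0$,
$$
t_1\sim\frac{\eta}{\varepsilon|\theta(\kappa)|L}=o(\Lambda).
$$
For $1\le g\le k_0$ and every $t$, we have $f_j(\kappa,t+gt_1)=e^{ih(j)}f_j(\kappa,t)$ with
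$$
h(\zeta)=-gt_1\big(\omega_\kappa(\zeta)-\omega_\kappa'(0)\zeta\big).
$$
Put $L'=\eta/(gt_1\varepsilon|\theta(\kappa)|)$, which lies in $[L/(2k_0),L]$. By (12), on $|\zeta|<L'$,
$$
h(\zeta)=h(0)\pm\frac\eta2L'(\zeta/L')^2+o(L').
$$
Also $D\le\delta L'$ for small $\varepsilon$. By Theorem 1 with $d=2$, the node $\kappa$ cannot be bad at $K+1$ times in progression with step $gt_1$.

Hence, for every $t$, it is bad at fewer than $\nu k_0$ of the times $t+t_1,\dots,t+k_0t_1$. Its set of bad times is closed, by Montel's theorem. Integrating over $t\in I_\varepsilon$, we find that this set meets $I_\varepsilon$ in measure at most $\nu\Lambda+k_0t_1$, uniformly in $\kappa$.

There are $O(1/\varepsilon)$ nodes and $\nu$ is arbitrary, so
$$
\frac1\Lambda\int_{I_\varepsilon}\varepsilon N(t)\,dt\to0 .
$$
Markov's inequality, (23), and a diagonal argument over rational $x$ and $\eta=1/2,1/3,\dots$ produce the sets $E_\varepsilon$. The last assertion follows because $\Delta\le\int A^2$. ∎

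At individual times of order $1/\varepsilon$, the arithmetic of $t$ enters.

THEOREM 6. (a) Let $A$ be analytic, or bell-shaped and non-degenerate. There is a countable set $\Sigma\subset\mathbb R$ such that times with $\varepsilon t\to\tau\notin\Sigma$ are relaxed.

(b) Let $A=\operatorname{sech}x$ and $t_0=\pi/(2\varepsilon)$. If
$$
\operatorname{dist}\big(t,\ q^{-1}t_0\mathbb Z\big)\to\infty\qquad\text{for every integer }q\ge1,
$$
then the times $t$ are relaxed.

PROOF: We may add $2\pi p\zeta$, $p\in\mathbb Z$, to (24) without changing $e^{ih_k(j)}$. So the proof of Theorem 4 applies once we find $m=o(L)$ and $p$ for which $h_k'+2\pi p=\gamma+o(1)$, with $\eta/8\le|\gamma|\le\eta/2$.

(a) Let $\Sigma$ consist of those $\tau$ for which $\tau\theta/(2\pi)$ is rational on a set of levels of positive measure, for some well. The wells form countably many smooth families. For each family, only countably many level sets of $\theta$ have positive measure, and the zero set is not among them. Thus $\Sigma$ is countable.

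If $\tau\notin\Sigma$, then for almost every $\kappa$ there are integers $m\ge1$ and $p$ with $2\pi p-m\tau\theta(\kappa)\in(\eta/4,\eta/3)$. This condition is open in $\kappa$. We may therefore choose $J$ so that one pair $m,p$ serves on each inner interval. Take $L=\sqrt{\log(1/\varepsilon)}$.

(b) The eigenvalues are exactly $1-\varepsilon(j+\frac12)$ [23]. In (24) we may thus use $2(\kappa+\varepsilon\zeta)^2/\varepsilon$ for $\omega_\kappa$, and then $h_k'=-2\pi mt/t_0$ exactly.

By Dirichlet's theorem there is $q\le q_0(\eta)$ such that $2\pi qt/t_0$ is within $\eta/8$ of $2\pi\mathbb Z$. By hypothesis this distance, divided by $\varepsilon$, tends to infinity. So some multiple $m=o(1/\varepsilon)$ of $q$ puts $2\pi mt/t_0$ at a distance between $\eta/8$ and $\eta/4$ from $2\pi\mathbb Z$. Take $L=\sqrt{m/\varepsilon}$. ∎

## 8. CONCLUSION

For every real analytic pulse without phase, the redistribution of mass caused by self-focusing is transient. Every weak limit point of $|\psi(\cdot,t)|^2$ as $\varepsilon\to0$ is close to $A^2$ when $t$ is large, and the local spectrum returns to the spike with the Weyl density (3). The mechanism is the variation of the recurrence time $T_W$ with the level $\kappa$, which dephases neighboring solitons.

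REMARK. We do not prove that the semiclassical limit exists at a fixed time, and the argument does not need it. Nor do we obtain a rate in (5), or describe the oscillations of $\psi$ on the scale $\varepsilon$. Whether their statistics agree with those of the random phase model of [15] is left open.

## APPENDIX A1. THE WKB ANALYSIS

The methods here are classical, and closely related quantization rules appear in [8, 9, 10]. We derive the precise form that we need. At $t=0$, in the variables $X_1=\Psi_1+\Psi_2$ and $X_2=\Psi_1-\Psi_2$, system (2) reads
$$
\varepsilon X_1'=(z-A)X_2,\qquad\varepsilon X_2'=(z+A)X_1 .
$$

Call an arc without turning points *progressive* if $\operatorname{Re}\int\sqrt{\kappa_0^2-A^2}$ has positive derivative along it. We use the basic theorem of the complex WKB method ([24], Chapter 6; [8], section 3). For $z$ near $\kappa_0$ and a given starting point there is a solution, holomorphic in $z$, which along each progressive arc from that point has the form
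$$
X=\exp\Big(\frac1\varepsilon\int\sqrt{z^2-A^2}\Big)\big((b,1/b)^T+O(\varepsilon)\big),\qquad b^2=\frac{z-A}{\sqrt{z^2-A^2}} . \tag{A.1}
$$
The Jost solutions have this form on the unbounded real intervals where $|A|<\kappa_0$.

We also use a rough bound. For any $\delta>0$, $z$ close enough to $\kappa_0$ and $\varepsilon$ small, the transfer matrix over a compact real interval has norm at most
$$
\exp\Big(\frac1\varepsilon\Big(\int\sqrt{(\kappa_0^2-A^2)_+}+\delta\Big)\Big).
$$
This follows by diagonalizing away from the turning points and applying Gronwall's inequality near them.

LEMMA A.1. Let $A$ be analytic and $\kappa_0$ admissible for $x$. There are $c>0$ and a disc $\Omega$ about $\kappa_0$ on which the following holds for small $\varepsilon$. Each well has a holomorphic action $\Phi_{W,\varepsilon}=\Phi_W+O(\varepsilon^2)$, real on the real axis, and
$$
m^\pm(x,0,z)=e^{S^\pm(z)/\varepsilon}\big(b^\pm(z)\varphi^\pm(z)+O(e^{-c/\varepsilon})\big), \tag{A.2}
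$$
where all terms are holomorphic and:

(i) $S^\pm=v^\pm$ on the real axis.

(ii) $|b^-|$ is comparable to the product of $|\cos(\Phi_{W,\varepsilon}/\varepsilon)|$ over the wells entirely to the left of $x$, and $|b^+|$ to the product over those entirely to the right.

(iii) The vectors $\varphi^\pm$ are bounded when $\operatorname{Im}z=O(\varepsilon)$. If $x$ lies in no well, then $|\det(\varphi^-,\varphi^+)|\asymp1$.

(iv) If $x\in W$, then $|\det(\varphi^-,\varphi^+)|\asymp|\cos(\Phi_{W,\varepsilon}/\varepsilon)|$, and $\varphi^-=(-1)^j\varphi^+$ where $\Phi_{W,\varepsilon}=\pi\varepsilon(j+\frac12)$.

PROOF: *One well.* Let $W=(x_1,x_2)$. We may assume $A>0$ on $W$, since the other sign is obtained by exchanging $X_1$ and $X_2$. Let $X_W^-$ and $X_W^+$ be real solutions (A.1) that grow towards $W$ in the forbidden intervals on its left and right. Their phases are measured from the turning points and their second components are positive there. In an unbounded interval we take a multiple of the Jost solution.

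Three Stokes sectors meet at $x_1$, and one of them contains the forbidden interval. Let $\chi$ be a solution (A.1) started in the upper one of the other two, and let $\chi^*$ be its Schwarz reflection in $(x,z)$. Any two of the three starting points can be joined by a progressive arc. The three Wronskians are therefore known up to factors $1+O(\varepsilon)$. After normalizing $\chi$, they give the usual connection formula: for $y\in W$,
$$
X_W^-=\chi+\chi^*,\qquad\chi(y)=\exp\Big(\frac i\varepsilon\int_{x_1}^y\sqrt{A^2-z^2}-\frac{i\pi}4\Big)\big(\mathbf b+O(\varepsilon)\big),
$$
where $\mathbf b=(ib_0,1/b_0)^T$ and $b_0=((A-z)/(A+z))^{1/4}$. In the same way,
$$
X_W^+=\tilde\chi+\tilde\chi^*,\qquad\tilde\chi(y)=\exp\Big(-\frac i\varepsilon\int_y^{x_2}\sqrt{A^2-z^2}+\frac{i\pi}4\Big)\big(\mathbf b+O(\varepsilon)\big).
$$

The progressive arcs for $\chi$ and $\tilde\chi$ run just above $W$. Both may be taken to end with the same short vertical segment descending to $y$. At its top both solutions are exponentially small, so $\det(\chi,\tilde\chi)=O(e^{-c/\varepsilon})$.

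Expand $\tilde\chi$ in the basis $\chi,\chi^*$, whose Wronskian is comparable to $1$. After shrinking $\Omega$, the exponentially small coefficient can be absorbed, and we obtain the exact identity
$$
X_W^+=\mu\chi+\mu^*\chi^*,\qquad\mu=ie^{-i\Phi_W/\varepsilon}(1+O(\varepsilon)).
$$
Write $\mu=ire^{-i\Phi_{W,\varepsilon}/\varepsilon}$, with $r=1+O(\varepsilon)$ and $\Phi_{W,\varepsilon}$ holomorphic and real on the real axis. Divide $X_W^+$ by $r$. The pair $X_W^\pm$ then has the properties in (iv).

*Crossing a forbidden interval.* Let $W'$ be the next well and let $S=\int\sqrt{z^2-A^2}$ be the action between the two wells. Start $X^-_{W'}$ close to $W$, and $X_W^+$ close to $W'$. Both then have the form (A.1) on nearly all of the interval between the wells, and their Wronskian is comparable to $|e^{-S/\varepsilon}|$. Cramer's rule and the rough bound give
$$
X_W^-=e^{S/\varepsilon}b_WX_{W'}^-+O(e^{\delta/\varepsilon})X_W^+,\qquad|b_W|\asymp|\cos(\Phi_{W,\varepsilon}/\varepsilon)| .
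$$
Here $\delta$ can be made arbitrarily small by the choice of the starting points and of $\Omega$.

Near $W'$ the last term is $O(|e^{-S/\varepsilon}|e^{C\delta/\varepsilon})$. By the rough bound, its continuation to $x$ contributes only to the error in (A.2). If $x$ lies in a forbidden interval, we use the same decomposition there, with the growing solution normalized at $x$.

Iterating from $-\infty$ to $x$ gives (A.2) for $m^-$, and the accumulated exponent equals $v^-$ for real $z$ by (9). The argument from $+\infty$ is the same. If $x\in W$, the vectors $\varphi^\pm$ correspond to $X_W^\pm(x)$. Otherwise they correspond to two solutions (A.1) with opposite roots, normalized at $x$. This gives (iii). ∎

PROOF OF PROPOSITION 1: Let $A$ be analytic. The nodes are the solutions of $\Phi_{W,\varepsilon}\in\pi\varepsilon(\mathbb Z+\frac12)$, and $z_\kappa$ is the inverse of
$$
\zeta=\frac{\Phi_{W,\varepsilon}(\kappa)-\Phi_{W,\varepsilon}(z)}{\pi\varepsilon}.
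$$
Since $\varepsilon L\to0$, (11) follows from (4).

If $A$ is even, then $\Psi^+(x)$ is $\Psi^-(-x)$ with its components exchanged. So at $t=0$ the eigenvalues are the zeros of $X_1X_2$ at $x=0$, for the left Jost solution. We have $\Psi^-=\Psi^+$ when $X_2(0)=0$ and $\Psi^-=-\Psi^+$ when $X_1(0)=0$. For analytic bell-shaped data, $X_W^\pm$ are real nonvanishing multiples of the Jost solutions. The nodes are thus eigenvalues, and the signs alternate.

Now let $A$ be bell-shaped and merely smooth. For real $z=\kappa$, the function $Y=(\kappa+A)^{-1/2}X_2$ solves
$$
Y''=\big(\varepsilon^{-2}(\kappa^2-A^2)+g(x,\kappa)\big)Y
$$
with smooth $g$. There is one simple turning point in $x<0$. Olver's Airy expansion with error bounds ([24], Chapter 11, section 7) applies locally uniformly in $\kappa$. Expanding the Airy functions at $x=0$, where $A'=0$, gives
$$
Y(0)=C_1\big(\cos\phi+O(\varepsilon^2)\big),\qquad Y'(0)=C_2\big(\sin\phi+O(\varepsilon^2)\big),\qquad\phi=\frac{\Phi_W}{2\varepsilon}-\frac\pi4+\varepsilon\phi_1(\kappa),
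$$
with $C_1C_2\ne0$ and $\phi_1$ smooth. Sign changes produce one eigenvalue for each $j$ with
$$
\Phi_W+2\varepsilon^2\phi_1=\pi\varepsilon(j+\tfrac12)+O(\varepsilon^3),
$$
alternately a zero of $Y(0)$ and of $Y'(0)$. These are the nodes.

By Taylor's formula, the $j$-th node from $\kappa$, for $|j|<4L$, is $\kappa+\varepsilon d_1j+\varepsilon^2d_2j^2+O(\varepsilon^3L^3)$. Here $d_1=1/\rho_W+o(1)$ and $2d_2=-\rho_W'/\rho_W^3+o(1)$. Let $z_\kappa$ be this quadratic polynomial plus the Lagrange interpolant of the remainders. On $|\zeta|\le5L$ the interpolant is $O(\varepsilon^3e^{CL})=o(\varepsilon^2)$, which proves (11). ∎

## APPENDIX A2. DROPPING THE BELL SHAPE

We complete the proof of Theorem 2 for arbitrary analytic $A$. The other wells force approximate zeros on $P$ and $Q$, and we divide these out.

Replace $l^\pm$ by $S^\pm$ in the definition of $P,Q$. The change in the exponents is $O(\varepsilon|\zeta|^2)$, so (20) is preserved. By (7) and (A.2),
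$$
P=e^{-it\omega_\kappa/2}\,\mathbf r\,\big(b^-\varphi^-+O(e^{-c/\varepsilon})\big),\qquad Q=e^{it\omega_\kappa/2}\,\mathbf r\,\big(b^+\varphi^++O(e^{-c/\varepsilon})\big), \tag{A.3}
$$
where $\mathbf r=H\mathbf e\,\mathcal T$ is a holomorphic row vector.

For each well $W'$, the function $\phi=\Phi_{W',\varepsilon}(z_\kappa(\zeta))/\varepsilon$ is real on the real axis and has derivative $-\pi\rho_{W'}/\rho_0+o(1)$. Recall that
$$
|\cos\phi|^2=\cos^2\operatorname{Re}\phi+\sinh^2\operatorname{Im}\phi .
$$
We can therefore choose $\xi_\pm\in[2L,2L+1]$ so that all these cosines are bounded below near the segments $\operatorname{Re}\zeta=\pm\xi_\pm$, $|\operatorname{Im}\zeta|\le1$.

Let $\alpha_0,\beta_0$ be the contributions to $\alpha,\beta$ of the well containing $x$, or zero if there is none. For $|\operatorname{Im}\zeta|\ge1$,
$$
|b^-|\ge e^{(\alpha-\alpha_0)|\operatorname{Im}\zeta|/\rho_0-o(L)},\qquad|b^+|\ge e^{(\beta-\beta_0)|\operatorname{Im}\zeta|/\rho_0-o(L)} . \tag{A.4}
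$$

Put $h=h_0/(1+|t|)$ with a small constant $h_0$. By hypothesis $1/h=e^{o(1/\varepsilon)}$. Let $\mathcal R$ be the rectangle $-\xi_-<\operatorname{Re}\zeta<\xi_+$, $|\operatorname{Im}\zeta|<h$, and let $\mathcal N$ be the $h/2$-neighborhood of its boundary.

On $\mathcal R\cup\mathcal N$ the quantities $e^{\pm it\omega_\kappa/2}$, $b^\pm$ and $\varphi^\pm$ are bounded. On $\mathcal N$ every cosine has modulus at least a constant times $h$. Using Lemma A.1 we can solve (A.3) for $\mathbf r$ there, and find $|\mathbf r|\le e^{o(1/\varepsilon)}$. By the maximum principle this also holds in $\mathcal R$. Hence, on $\mathcal R\cup\mathcal N$,
$$
P=b^-\tilde P+E,\qquad\tilde P=e^{-it\omega_\kappa/2}\,\mathbf r\varphi^-,\qquad E=O(e^{-c/(2\varepsilon)}).
$$

Consider the Cauchy integral
$$
\mathcal C(\zeta)=\frac1{2\pi i}\oint_{\partial\mathcal R}\frac{E(w)\,dw}{b^-(w)(w-\zeta)} .
$$
It is uniformly $O(e^{-c/(3\varepsilon)})$, since the contour can be moved within $\mathcal N$. Its jump across $\partial\mathcal R$ is $E/b^-$. So the function
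$$
P_1=\tilde P+\mathcal C\ \text{ inside }\mathcal R,\qquad P_1=P/b^-+\mathcal C\ \text{ outside }\mathcal R
$$
is holomorphic for $-\xi_-\le\operatorname{Re}\zeta\le\xi_+$, $|\operatorname{Im}\zeta|\le L$. Define $Q_1$ in the same way.

Use (20) and (A.4) for $|\operatorname{Im}\zeta|\ge1$, and the maximum principle for $|\operatorname{Im}\zeta|\le1$. This gives
$$
|P_1|\le e^{(\alpha_0/\rho_0-\eta)|\operatorname{Im}\zeta|+o(L)},\qquad|Q_1|\le e^{(\beta_0/\rho_0-\eta)|\operatorname{Im}\zeta|+o(L)},
$$
uniformly for $|t|\le t_{\max}$. Since $b^\pm$ are bounded on the real axis, $|P_1(\zeta_*)|+|Q_1(\zeta_*)|$ is bounded below.

If $x$ lies in no well, then $\alpha_0=\beta_0=0$, and this contradicts Lemma 2(ii).

If $x\in W$, then $\alpha_0/\rho_0=\sigma(\kappa)$ and $\beta_0/\rho_0=\pi-\sigma(\kappa)$. By Lemma A.1(iv),
$$
P_1(j)=\pm f_j(\kappa,t)\,Q_1(j)+O(e^{-c/(3\varepsilon)}),
$$
and the error is $o(e^{-L})$ because $\varepsilon L\to0$. After multiplication by a constant, $P_1$ and $\pm Q_1$ satisfy (14) with some $D=o(L)$. So $\kappa$ is bad, contrary to $\kappa_*\notin B$. This completes the proof of Theorem 2. ∎
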